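# Magnon Crystallization at Positive Temperature in the Kagome Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbor quantum Heisenberg antiferromagnet on the kagome lattice, with arbitrary spin, in a field $h$ slightly below the saturation field $h_s$. We prove that it breaks translation symmetry at all temperatures up to a constant times $(h_s-h)/\log^2(h_s-h)$. This establishes the magnon crystal phase predicted by Zhitomirsky and Tsunetsugu, on their predicted temperature scale up to the logarithmic factor. The proof describes the zero-energy states at saturation by loop tilings and derives from them an energy bound for defects. This bound enters a quantum Peierls argument that needs neither reflection positivity nor a nearby classical Hamiltonian. The results hold for every XXZ anisotropy $\Delta>-1/2$.

**Contents.** 1. Introduction. 2. Loop tilings and crystal states. 3. Proof of the Peierls inequality. 4. Crystalline order.

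## 1 Introduction

In a strongly polarized kagome antiferromagnet, destructive interference can trap a lowered spin, or magnon, on a single hexagon. Schulenburg, Honecker, Schnack, Richter and Schmidt [1] used this to construct exponentially many ground states at the saturation field. The densest are three *magnon crystals*, in which every third hexagon is occupied. For spin $1/2$ they are the states of the $7/9$ magnetization plateau [2], and magnon crystals have been reported in a kagome compound [3].

Zhitomirsky and Tsunetsugu [4] predicted that the crystalline order survives at positive temperature. They replaced the magnet by Baxter's hard-hexagon gas [5] and obtained a transition temperature proportional to $h_s-h$. This approximation omits the excited states, as well as the many zero-energy states in which magnons occupy long loops. Schnack, Schulenburg, Honecker and Richter [6] found numerical evidence for the transition on lattices of up to 72 sites. To our knowledge, its existence has not been proved. The established quantum Peierls arguments use either a classical reference Hamiltonian [7, 8, 9, 10] or reflection positivity [11], and neither is at hand here.

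We place the spins on the edges of a triangular lattice. For $L\in3\mathbb N$ let $\mathbb T=(\mathbb Z/L\mathbb Z)^2$, with directed edges from $x$ to $x+(1,0)$, $x+(0,1)$ and $x-(1,1)$. Two edges are neighbors if they are sides of a common triangle. The $3L^2$ edges then form a kagome lattice, whose hexagons correspond to the vertices of $\mathbb T$. For spin $S\in\frac12\mathbb N$ and $\Delta>-\frac12$, the Hamiltonian is

$$
\sum_{\langle e,e'\rangle}\big(S^1_eS^1_{e'}+S^2_eS^2_{e'}+\Delta S^3_eS^3_{e'}\big)-h\sum_eS^3_e .\tag{1.1}
$$

The Heisenberg model is the case $\Delta=1$. The saturation field is $h_s=2S(2\Delta+1)$, and we put $\mu=h_s-h$.

### 1.1 Main results

Give the vertex $x$ the color $\operatorname{col}(x)=x_1+x_2 \bmod 3$, and give an edge the color missing from its endpoints. With $\zeta=e^{2\pi i/3}$, the order parameter is

$$
m_L=L^{-2}\sum_e\zeta^{\operatorname{col}(e)}S^3_e .
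$$

Its expectation in the three crystals is $\zeta^\sigma/6$, $\sigma=0,1,2$. In the Gibbs state $\omega$ of (1.1) at inverse temperature $\beta$, translation invariance gives $\omega(m_L)=0$.

**Theorem 1.1 (Magnon crystallization).** *There are $\mu_*\in(0,1/e)$ and $c_*,C_*>0$, depending only on $S$ and $\Delta$, such that the following holds. If $0<\mu\le\mu_*$ and $\beta\mu\ge C_*\log^2(1/\mu)$, then*

$$
\liminf_{L\to\infty}\ \omega(|m_L|)\ \ge\ \frac16-e^{-c_*\sqrt{\beta\mu}}\ \ge\ \frac1{12}.
$$

**Corollary 1.2 (Symmetry breaking).** *For the same parameters, the infinite system has three mutually disjoint KMS states that are permuted cyclically by the translation $(1,0)$.*

Both statements are proved in Section 4. The KMS state is unique at high temperature [12], so the model has a phase transition. We do not compute the constants, remove the logarithm, or determine the nature of the transition.

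Our starting point is an idea of Nachtergaele, Warzel and Young [13]. For a truncated quantum Hall Hamiltonian, they describe an exponentially degenerate zero-energy space by tilings and read off the maximal filling from the tiles. They then pass from local to global energy bounds with the martingale method [14]. Here the tiles are loops, as in the work of Motruk and Mielke [15] on finite plane graphs.

Two new difficulties arise. The flat magnon band touches a dispersive one [16], so there is no uniform gap at saturation. Also, the three crystals are not orthogonal on any finite region. Section 3 shows that below saturation the Hamiltonian nevertheless dominates an operator counting crystal defects. We use this inequality only as a tool and do not pursue its consequences at zero temperature.

Section 4 turns the inequality into a bound on thermal probabilities of contours. Contours are erased by shifting their interiors, as in Dobrushin's argument for lattice gases [17]. The gain is measured by a version of the Roepstorff–Araki–Sewell inequality [12, Section 5.3]. Exponential weights in the style of Agmon control the quantum fluctuations, much as exponential localization does in [11].

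### 1.2 Reformulation

Let $n_e=S-S^3_e$ and $N=\sum_en_e$. A *configuration* $\eta$ is a list of values of the $n_e$. Functions of $\eta$ are identified with diagonal operators. For a triangle $T$, let $n_T=\sum_{e\in T}n_e$ and

$$
k_T=\tfrac32S^2+\sum_{\{e,e'\}\subset T}\big(S^1_eS^1_{e'}+S^2_eS^2_{e'}-\tfrac12S^3_eS^3_{e'}\big),\qquad h_T=k_T+(\Delta+\tfrac12)\sum_{\{e,e'\}\subset T}n_en_{e'} .
$$

Put $H_0=\sum_Th_T$, $q_T=\frac12(n_T-\frac13)$ and $h^\mu_T=h_T-\mu q_T$. Up to a constant, (1.1) equals

$$
H=\sum_Th_T^\mu=H_0-\mu\,(N-L^2/3).
$$

For $S=\frac12$ the eigenvalues of $k_T$ are $0$ and $\frac32$. Writing each spin as a symmetric sum of $2S$ spins $\frac12$ expresses $2Sk_T$ as a sum of such operators. Hence $k_T\ge0$ and $h_T\ge0$ for all $S$.

On one-magnon states, $h_T$ is $S$ times the all-ones matrix. A null vector with $n_T=n\ge2$ must have all its magnons on one edge. The $(n-1,1,0)$ components of $k_T\phi=0$ and their permutations then force it to vanish. Therefore

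$$
\ker h_T=\mathbb C|0\rangle\oplus\Big\{\sum_{e\in T}a_e|e\rangle:\ \sum_{e\in T}a_e=0\Big\},\tag{1.2}
$$

where $|0\rangle$ is the empty state and $|e\rangle$ has one magnon on $e$. Let $\Pi_T$ be the projection onto this kernel.

Distances are taken in the maximum norm, and $B_s(x)$ is the closed ball of radius $s$, a square. Adjacency and connectedness refer to the triangular lattice. An edge or triangle lies in a vertex set $B$ if all its vertices do, and $H_B=\sum_{T\subset B}h_T$. Constants $c,C>0$ depend only on $S$ and $\Delta$ unless indicated, and $L$ is always large.

## 2 Loop tilings and crystal states

### 2.1 Definition of loop tilings

Let $B$ be a square that does not wrap around the torus. A *curve* in $B$ is a chain of distinct triangles of $B$ in which consecutive triangles share a side. It either closes up or leaves $B$ through a boundary edge at both ends. Curves are paths in the dual honeycomb lattice. Thus a closed curve is either a *hexagon*, made of the six triangles at its center vertex, or has at least eight triangles.

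A *tiling* of $\eta$ in $B$ assigns to each magnon in $B$ a curve crossing the magnon's edge, so that no two curves share a triangle.

### 2.2 The zero-energy space

**Lemma 2.1 (Support of zero modes).** *If $H_B\psi=0$ and $\psi(\eta)\neq0$, then $\eta$ has a tiling in $B$.*

For plane graphs without open boundary edges, this follows from [15]. We give a different proof, based on a statement about polynomials in $t_1,\dots,t_n$. Write $\partial_i=\partial/\partial t_i$ and $\partial_0=0$. For a map $\varphi$ from $\{0,\dots,n\}$ to the vertices of a finite tree, set

$$
p_\varphi=\prod_a\sum_{i\in U_a}t_i .
$$

Here $a$ runs over the edges of the tree, and $U_a$ is the set of $i$ for which $a$ separates $\varphi(i)$ from $\varphi(0)$. The derivative $\partial_i-\partial_k$ kills all factors except those on the path from $\varphi(i)$ to $\varphi(k)$.

**Lemma 2.2 (Tree products).** *Let $d(i,k)=d(k,i)\in\mathbb N_0$, and suppose $(\partial_i-\partial_k)^{d(i,k)+1}p=0$ for all $i\ne k$. Then $p$ is a linear combination of products $p_\varphi$ with $\operatorname{dist}(\varphi(i),\varphi(k))\le d(i,k)$ for all $i\neq k$.*

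*Proof.* We use induction on $n$ and, for fixed $n$, on $d(0,n)$. The case $n=0$ is trivial. We may assume that $p\neq 0$ and that each $d(i,k)$ is minimal. Then $d$ satisfies the triangle inequality, by the binomial theorem.

By induction, $p|_{t_n=0}=\sum c_\varphi p_\varphi$ with admissible maps $\varphi$ on $\{0,\dots,n-1\}$. For each $\varphi$, the balls of radii $d(i,n)$ about the points $\varphi(i)$ intersect pairwise. Subtrees of a tree have the Helly property, so these balls share a vertex. Taking it as the image of $n$ gives an admissible extension $\tilde\varphi$, and

$$
p-\sum c_\varphi p_{\tilde\varphi}=t_n\,p' .
$$

The left side satisfies the hypothesis. The degree of a polynomial along a fixed direction is additive under products. So if $p'\neq0$, it satisfies the hypothesis with every $d(i,n)$ lowered by one, and the inner induction applies to it. Finally, multiplying $p_\varphi$ by $t_n$ amounts to moving $n$ to a new leaf attached at $\varphi(n)$. ∎

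*Proof of Lemma 2.1.* Fix the configuration outside $B$ and form $\Psi(z)=\sum_\eta\psi(\eta)\prod_ez_e^{\eta_e}$. By (1.2), $\partial_{z_e}^2\Psi=0$ for every edge of $B$, and $\sum_{e\in T}\partial_{z_e}\Psi=0$ for every $T\subset B$. Hence $\Psi$ is a polynomial in the linear forms $\sum_ea_ez_e$ whose coefficients sum to zero on each triangle.

Each triangle is a directed cycle and $B$ is simply connected, so such an $a$ is a discrete gradient. Number the vertices of $B$ as $0,\dots,n$. Let $t_i=\sum_{e\ni i}\pm z_e$, with the plus sign on incoming edges. Then $\Psi=p(t_1,\dots,t_n)$, and $(\partial_i-\partial_k)^2p=0$ for adjacent $i,k$.

Apply Lemma 2.2 with $d=1$ for adjacent pairs and $d=\deg p$ otherwise. We have $\sum_{i\in U}t_i=\sum_{e\in\partial U}\pm z_e$, where $\partial U$ is the edge boundary of $U$ in $B$. So $\Psi$ is a combination of products of such forms with pairwise disjoint sets $\partial U_a$. The monomial of $\eta$ occurs in one of these products, which means that $\eta$ selects one edge from each $\partial U_a$.

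An edge boundary contains zero or two sides of each triangle, and hence decomposes into curves. Disjoint edge boundaries cannot pass through the same triangle. The curves through the selected edges form a tiling. ∎

### 2.3 Basic properties of crystal states

The *star* of a vertex $x$ consists of the six edges at $x$. Its *rim* consists of the six edges joining neighbors of $x$. Let $\chi_x$ indicate that the star carries exactly one magnon and the rim carries none. Let $\pi_x\le\chi_x$ be the projection onto an empty rim and the *localized magnon* $6^{-1/2}\sum_{e\ni x}\pm|e\rangle$, with signs as above. By (1.2),

$$
\operatorname{ran}\pi_x=\operatorname{ran}\chi_x\cap\bigcap_{T\ni x}\ker h_T,\qquad \sum_{T\ni x}q_T\,\chi_x=0,\qquad \sum_{T\ni x}h_T^\mu\,\pi_x=0.\tag{2.1}
$$

For a vertex set $B$ and a color $\sigma$, let $P_B^\sigma$ be the product of the commuting projections $\pi_x$ with $x\in B$ of color $\sigma$. The range of $P^\sigma_{\mathbb T}$ is spanned by the crystal of color $\sigma$, which has $H$-energy zero. Let $G_B$ be the projection onto the sum of the three ranges $\operatorname{ran}P_B^\sigma$. It decreases as $B$ grows.

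We call $\eta$ *$\sigma$-consistent on $B$* if $\chi_x(\eta)=1$ for all $x\in B$ of color $\sigma$. In that case the $\sigma$-colored side of every triangle in $B$ is empty. Let $F_B$ indicate that $\eta$ is consistent with no color on $B$, and $M_B$ that it is consistent with at least two. Note that $F_BG_B=0$.

The triangles $\{x,x+(1,0),x+(1,1)\}$, called *upward*, partition the edges. Let $\Pi_B$ be the product of the $\Pi_T$ over upward triangles in $B$. Then $G_B\le\Pi_B$ and $1-\Pi_B\le CH_B$. A subscript $x,s$ stands for $B_s(x)$.

**Lemma 2.3 (Overlaps).** *For $1\le s\le L/2$ we have $\|M_{x,s}\Pi_{x,s}\|\le\varepsilon_s:=Ce^{-cs^2}$. If $s$ is large and $B\cap B'\supset B_s(x)$, then*

$$
\Big\|G_B-\sum_\sigma P_B^\sigma\Big\|\le2\varepsilon_s,\qquad\|G_BG_{B'}-G_{B\cup B'}\|\le C\varepsilon_s .
$$

*Proof.* Suppose $\eta$ is consistent with $\sigma\ne\tau$ on $B_s(x)$. Each upward triangle in this square is then empty or has a single magnon on its side of the third color. At least $cs^2-1$ of them are occupied, one for each $\sigma$-vertex of $B_{s-1}(x)$.

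The projections $\Pi_T$ act on disjoint edges and preserve $n_T$, and $\|\Pi_T|e\rangle\|^2=2/3$. Summing over the pairs $\sigma,\tau$ gives $\|\Pi_{x,s}M_{x,s}\Pi_{x,s}\|\le3(2/3)^{cs^2-1}$.

For $\sigma\ne\tau$ we have $P^\sigma_BP^\tau_{B'}=P^\sigma_BM_{x,s}\Pi_{x,s}P^\tau_{B'}$, which has norm at most $\varepsilon_s$. The Gram operator of the three ranges is thus within $2\varepsilon_s$ of the identity. The same follows for $\sum_\sigma P^\sigma_B$ on its range, which is $\operatorname{ran}G_B$. The last bound follows from $P_B^\sigma P^\sigma_{B'}=P^\sigma_{B\cup B'}$. ∎

**Lemma 2.4 (Local rigidity).** *For each $j\ge1$ there is $C_j$ such that $1-G_{x,j}\le C_j(F_{x,j+6}+H_{x,j+6})$.*

*Proof.* These operators act on a bounded number of spins. It therefore suffices to show that a vector $\phi$ killed by $F_{x,j+6}$ and $H_{x,j+6}$ lies in $\operatorname{ran}G_{x,j}$.

Let $W$ be the set of edges in $B_2(x+(j+4,0))$. It is disjoint from the edges in $B_{j+1}(x)$. Expand $\phi=\sum_\xi|\xi\rangle\otimes\phi_\xi$ in the configurations $\xi$ on $W$.

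If $\xi$ has magnons on edges of two colors, then $\phi_\xi$ is supported on configurations consistent with the third color $\tau$. By (2.1), $\phi_\xi\in\operatorname{ran}P^\tau_{x,j}$.

For any other $\xi$ with $\phi_\xi\ne0$, consistency forces at least three magnons in $W$, all on edges of one color. Choose one of them, and a triangle with sides in $W$ that contains it. By (1.2), $\phi_\xi=-\phi_{\xi'}-\phi_{\xi''}$, where the magnon has been moved to the other two sides. Both $\xi'$ and $\xi''$ fall under the previous case. ∎

## 3 Proof of the Peierls inequality

Fix $a\geq1$ so large that the last bound in Lemma 2.3, with $s=a$, is at most $1/4$. Put $j=8a+2$ and $k=j+6$, and define the defect operator

$$
D=\sum_{x\in\mathbb T}(1-G_{x,j}).
$$

**Theorem 3.1 (Peierls inequality).** *There are $\mu_*,c>0$ such that $H\ge c\mu D$ for all $0<\mu\le\mu_*$ and all large $L$.*

We first show that $D$ controls defects on all scales. We then use tilings to bound the number of magnons.

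### 3.1 The martingale method

**Lemma 3.2 (Uniform local gap).** *For all $s\ge1$, $\ \sum_x(1-G_{x,s})\le Cs^2D$.*

*Proof.* We adapt the argument of [14] and [13, Section 3.1]. Let $I,J\subset\mathbb Z/L\mathbb Z$ be intervals or the whole circle, with $|J|\geq2a+1$. Split $I$ into $n\ge2$ consecutive intervals $I_i$ with lengths between $2a+1$ and $4a+1$. Set

$$
G_i=G_{(I_1\cup\dots\cup I_i)\times J},\qquad g_i=G_{(I_{i-1}\cup I_i)\times J}.
$$

Let $E_1=1-G_2$, and $E_i=G_i-G_{i+1}$ for $2\le i<n$. These are mutually orthogonal projections with sum $1-G_n$. Lemma 2.3 gives $\|E_ig_{i+1}\|\le1/4$.

For $i\le n-2$, the projection $g_{i+1}$ commutes with $G_m$ when $m\ge i+1$, by nesting. It also does so when $m\le i-2$, by disjointness of supports. Hence $E_ig_{i+1}=E_ig_{i+1}\tilde E_i$, where $\tilde E_i=E_{i-2}+E_{i-1}+E_i$ and undefined terms are omitted. For $i=n-1$ the same identity holds with $\tilde E_i=1-G_n$. Thus

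$$
\|E_i\psi\|\le\|(1-g_{i+1})\psi\|+\tfrac14\|\tilde E_i\psi\|,\qquad\sum_i\|\tilde E_i\psi\|^2\le4\|(1-G_n)\psi\|^2 .
$$

Taking $\ell^2$-norms in $i$ yields $1-G_n\le4\sum_i(1-g_i)$. For $s>j$, applying this in both coordinate directions gives

$$
1-G_{x,s}\le16\sum_{y\in B_s(x)}(1-G_{y,j}).
$$

For $s\le j$ this holds by monotonicity. Summing over $x$ completes the proof. ∎

### 3.2 A weighted filling bound

Let $r$ be a large integer and $R=r^6$. Put $\bar w(x)=e^{-|x|/r^3}$, and let $w=\bar w$ on $B_R(0)$ and $w=0$ elsewhere.

Each configuration assigns a color $\sigma_x$ to every vertex $x$. Take the largest square $B_s(x)$ on which $\eta$ is consistent with some color, and let $\sigma_x$ be the least such color. Then

$$
\eta\text{ is $\tau$-consistent on }B_s(x)\text{ and }M_{x,s}(\eta)=0\quad\Longrightarrow\quad\sigma_x=\tau.\tag{3.1}
$$

Let $o(T)$ be the lower left vertex of $T$, and let $x_T$ be the vertex of $T$ with color $\sigma_{o(T)}$. For a constant $c_0>0$, define the diagonal operator

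$$
\mathcal Q_z=\sum_Tw(x_T-z)\,q_T+c_0\sum_xw(x-z)F_{x,k}.
$$

We need two indicators. First, $U_z=1$ if $\eta$ has no tiling in $B_{2R}(z)$. Second, $Y_z=0$ if there is a color $\tau$ such that $\eta$ is $\tau$-consistent on $B_{2R}(z)$ and $\sigma_x=\tau$ throughout this square. Otherwise $Y_z=1$.

**Lemma 3.3 (Filling bound).** *There is $c_0>0$ such that, for all large $r$,*

$$
\mathcal Q_z\le CR^2\Big(U_z+e^{-r^3}Y_z+\sum_{y\in B_{2R}(z)}Y_zM_{y,r}\Big).
$$

*Proof.* Take $z=0$. We always have $\mathcal Q_0\le CR^2$, and $Y_0=0$ implies $\mathcal Q_0=0$ by (2.1). It remains to show $\mathcal Q_0\le\mathcal E:=CR^2e^{-r^3}$ when $\eta$ has a tiling in $B_{2R}(0)$ and all the $M_{y,r}$ vanish.

Fix such a tiling. Call a triangle of $B_{2R}(0)$ *loose* if it lies on no hexagon of the tiling, and set

$$
\mathcal A=\sum_{T\text{ loose}}\bar w(o(T)).
$$

The center $u$ of a hexagon of the tiling has $\chi_u=1$. If two triangles share a side and both lie on hexagons, the centers coincide or are the two opposite vertices. In either case the centers have the same color. Consequently, if $B_{s+1}(y)\subset B_{2R}(0)$ contains no loose triangle, then $\eta$ is consistent on $B_s(y)$ with the common color of these centers.

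With $s=k$, this gives $\sum_xw(x)F_{x,k}\le C'\mathcal A$, where $C'$ does not depend on $r$.

Let $y_T=x_T$ for loose $T$, and let $y_T$ be the center of the hexagon through $T$ otherwise. Suppose $o(T)\in B_{R+1}(0)$ and $y_T\ne x_T$. By the observation above with $s=r$, and by (3.1), there is a loose triangle in $B_{r+1}(o(T))$. Moreover, for $|u-u'|\le10$,

$$
|w(u)-w(u')|\le Cr^{-3}\bar w(u)+Ce^{-r^3}.
$$

Replacing every $x_T$ by $y_T$ therefore changes $\mathcal Q_0$ by at most $Cr^2r^{-3}\mathcal A+\mathcal E$. After this replacement the hexagons contribute zero, by (2.1). What is left of the first sum is

$$
\tfrac12\sum_{T\text{ loose}}w(x_T)\,n_T-\tfrac16\sum_{T\text{ loose}}w(x_T).\tag{3.2}
$$

A magnon contributing to (3.2) is counted in two triangles. Its curve is not a hexagon, so the curve contains eight loose triangles within distance ten of the magnon. Different magnons have disjoint curves. Hence (3.2) is at most $(\frac18-\frac16+Cr^{-3})\mathcal A+\mathcal E$. Altogether,

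$$
\mathcal Q_0\le\big(-\tfrac1{24}+Cr^{-1}+c_0C'\big)\mathcal A+\mathcal E .
$$

Choose $c_0=1/(48C')$ and $r$ large. ∎

### 3.3 Proof of Theorem 3.1

We estimate the three terms in Lemma 3.3. By Lemma 2.1, $U_z$ annihilates $\ker H_{z,2R}$. Therefore $\sum_zU_z\le C_rH_0$, with $C_r$ independent of $L$.

Suppose $\eta$ is consistent with some color on $B_{s+4R}(z)$ and $M_{z,s}(\eta)=0$. For $x\in B_{2R}(z)$ we have

$$
B_s(z)\subset B_{s+2R}(x)\subset B_{s+4R}(z),
$$

so (3.1) gives $Y_z=0$. We also have $Y_z=0$ if $\eta$ is consistent with some color on all of $\mathbb T$. With Lemma 2.3, these facts give

$$
\|Y_zG_{z,s+4R}\|\le\varepsilon_s,\qquad Y_zG_{\mathbb T}=0.
$$

For a vector $\psi$, put $u_{z,s}=\|(1-G_{z,s})\psi\|$ and decompose

$$
\psi=(1-G_{z,r+4R})\psi+\sum_{r\le s\le L/2}(G_{z,s+4R}-G_{z,s+4R+1})\psi+G_{\mathbb T}\psi .
$$

With $v_z=\sum_{s\ge r}\varepsilon_su_{z,s+4R+1}$, we obtain for $y\in B_{2R}(z)$

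$$
\|Y_z\psi\|\le u_{z,r+4R}+v_z,\qquad\|Y_zM_{y,r}\psi\|\le\|(1-\Pi_{y,r})\psi\|+\varepsilon_ru_{z,r+4R}+v_z .
$$

In the second bound we split the first term of the decomposition with $\Pi_{y,r}$ and used $G_{z,r+4R}\le\Pi_{y,r}$.

Lemma 3.2 says that $\sum_zu_{z,s}^2\le Cs^2\langle\psi,D\psi\rangle$. Minkowski's inequality in $z$ then gives

$$
\sum_zY_z\le CR^2D,\qquad\sum_z\sum_{y\in B_{2R}(z)}Y_zM_{y,r}\le CR^2r^2H_0+CR^4e^{-cr^2}D .
$$

Now sum Lemma 3.3 over $z$ and divide by $\sum_xw(x)\ge1$. Since $\sum_Tq_T=N-L^2/3$, we get

$$
N-L^2/3+c_0\sum_xF_{x,k}\le C_rH_0+CR^6e^{-cr^2}D .
$$

Lemma 2.4 gives $D\le C(\sum_xF_{x,k}+H_0)$. Fixing $r$ large enough, we find $\mu_*,c>0$ with

$$
H_0\geq\mu_*\,(N-L^2/3+cD).
$$

Multiplying by $\mu/\mu_*\le1$ and using $H_0\ge0$ proves the theorem. ∎

## 4 Crystalline order

From now on $0<\mu\le\mu_*<1/e$, and $\ell$ is a large integer. We give $r$ a new value, $r=\lceil C_1\sqrt{\log\ell}\,\rceil$, where $C_1$ is chosen so that $\varepsilon_{r-1}\le\ell^{-10}$. Put $Q_x=1-G_{x,2r+2}$. By Theorem 3.1 and Lemma 3.2,

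$$
H\ge\kappa\sum_xQ_x,\qquad\kappa:=c\mu/r^2\le1.\tag{4.1}
$$

Our standing assumptions are

$$
\mu\ge\ell^{-1/20},\qquad\beta\kappa\ge72\log\ell,\qquad L\ge\ell^2.\tag{4.2}
$$

### 4.1 Labels and their entropy

Give the vertex $x$ the *label* $\lambda_x=\sigma$ if $\eta$ is $\sigma$-consistent on $B_r(x)$ and $M_{x,r-1}(\eta)=0$. If there is no such color, $x$ is *unlabeled*, and we write $\lambda_x=*$. Adjacent labeled vertices have the same label.

Let $\nu_x$ indicate that $x$ is unlabeled. An operator $0\le O\le1$ and a projection $G$ always satisfy

$$
O\le2(1-G)+2\|OG\|.\tag{4.3}
$$

Since $\nu_x\le F_{x,r}+M_{x,r-1}$, Lemma 2.3 gives

$$
\nu_x\le2Q_x+2\ell^{-10}.\tag{4.4}
$$

The next lemma bounds the number of states with few defects. It is the reason why only a logarithm is lost in Theorem 1.1.

**Lemma 4.1 (Entropy bound).** *Let $\Lambda\subset\mathbb T$, and let $E$ be a set of edges containing all edges in $B_{2r+3}(x)$ for every $x\in\Lambda$. Let $n_\partial$ be the number of edges of $E$ with an endpoint outside $\Lambda$. Then, with the trace taken over the spins in $E$,*

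$$
\log\operatorname{Tr}\exp\Big(-36\log\ell\sum_{x\in\Lambda}Q_x\Big)\le C(1+n_\partial)+\ell^{-8}|\Lambda| .
$$

*Proof.* For a pattern of labels $\lambda$ on $\Lambda$, let $P_\lambda$ be the corresponding diagonal projection. Call $x$ a *center* of $\lambda$ if $\lambda_x=\operatorname{col}(x)$. Define

$$
A_x=\sum_{\lambda:\ x\text{ is a center}}P_\lambda(1-\pi_x)P_\lambda,\qquad A=\sum_{x\in\Lambda}(\nu_x+A_x).
$$

We first compare $A$ with $\sum Q_x$. Labels outside $B_{r+2}(x)$ commute with $\pi_x$ and can be dropped from the definition of $A_x$. Let $P'$ project onto the event that all the remaining labels equal $\sigma$. For a unit vector $\phi\in\operatorname{ran}P^\sigma_{x,2r+2}$, Lemma 2.3 gives $\|(1-P')\phi\|\le Cr^2\ell^{-10}$.

If $\sigma\ne\operatorname{col}(x)$, then $A_xP'=0$. If $\sigma=\operatorname{col}(x)$, then $A_xP'=P'(1-\pi_x)P'$ and $(1-\pi_x)\phi=0$. In both cases $\|A_x\phi\|\le Cr^2\ell^{-10}$. Lemma 2.3 now gives $\|A_xG_{x,2r+2}\|\le\ell^{-9}$. By (4.3) and (4.4),

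$$
A\le4\sum_{x\in\Lambda}Q_x+C\ell^{-9}|\Lambda|.\tag{4.5}
$$

Next we bound $\operatorname{Tr}e^{-tA}$. The operator $A$ commutes with every $P_\lambda$. Fix a pattern with $n$ unlabeled vertices. Its centers are pairwise nonadjacent. The range of $P_\lambda$ lies in the subspace on which $\chi_x=1$ for every center, and on which every edge joining two labeled non-centers is empty.

On this subspace, the $\pi_x$ of the centers are rank-one projections on distinct six-dimensional tensor factors. At most $6n+n_\partial$ spins are unconstrained. The min-max principle gives

$$
\operatorname{Tr}P_\lambda e^{-tA}\le e^{-tn}(1+5e^{-t})^{|\Lambda|}(2S+1)^{6n+n_\partial}.
$$

The labeled vertices form at most $1+6n+n_\partial$ components, and the label is constant on each. Summing over the patterns, we obtain

$$
\log\operatorname{Tr}e^{-tA}\le C(1+n_\partial)+Ce^{-t}|\Lambda|.
$$

Take $t=9\log\ell$ and use (4.5). ∎

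As a first application, take $\Lambda=\mathbb T$. Since $\operatorname{Tr}e^{-\beta H}\ge1$, Jensen's inequality gives $\frac\beta2\omega(H)\le\log\operatorname{Tr}e^{-\beta H/2}$. By (4.1), (4.2) and Lemma 4.1, the right side is at most $C+\ell^{-8}L^2$. Translation invariance, (4.1) and (4.4) then yield

$$
\omega(\nu_x)\le C\ell^{-4}.\tag{4.6}
$$

### 4.2 Contours and long-range order

Partition $\mathbb Z/L\mathbb Z$ into intervals with lengths in $[\ell,2\ell)$. Products of two such intervals are *blocks*. Two blocks *touch* if their distance is one. A block is *bad* if it contains at least $\ell/100$ unlabeled vertices, and *good* otherwise.

A *contour of size $n\geq1$* consists of the following data.

1. A set $\Gamma$ of $n$ blocks, not necessarily connected.
2. Integers $\rho_b\in[\ell/8,\ell/4]$ for $b\in\Gamma$. They define the rectangles $X_b=\{x:\operatorname{dist}(x,b)\le\rho_b\}$ and their union $X=X(\Gamma)$.
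3. A color $\sigma_O$ for each component $O$ of $\mathbb T\setminus X$.

A configuration is *compatible* with the contour if all blocks of $\Gamma$ are bad and every vertex of $O$ adjacent to $X$ has label $\sigma_O$.

The sides of the $X_b$ cut each block touching $\Gamma$ into a bounded number of rectangles, so $\mathbb T\setminus X$ has at most $Cn$ components. A given $\Gamma$ therefore supports at most $(C\ell)^n$ contours.

**Lemma 4.2 (Contour bound).** *Under (4.2), the configurations compatible with a given contour of size $n$ have $\omega$-probability at most $\exp(-\ell^{1/4}n)$.*

We postpone the proof to Section 4.3 and first derive long-range order.

**Proposition 4.3 (Order of the labels).** *Under (4.2), $\ \omega(\lambda_x=\lambda_y\ne*)\ge1-C/\ell$ for all $x,y\in\mathbb T$.*

*Proof.* Fix $\eta$. The good blocks touching a given bad block $b$ contain fewer than $8\ell/100$ unlabeled vertices. We can thus choose $\rho_b\in[\ell/8,\ell/4]$ so that none of these is at distance $\rho_b+1$ from $b$. Let $Z$ be the union of all the $X_b$ and all unlabeled vertices. Its components are called *islands*.

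Let $\Gamma$ be a component of the set of bad blocks under touching. A vertex outside $X(\Gamma)$ and adjacent to it lies in a good block, at distance $\rho_b+1$ from some $b\in\Gamma$. Such a vertex is labeled. Different components give sets $X(\Gamma)$ at distance at least $\ell/2$. Hence each $X(\Gamma)$ is an island.

Every other island consists of unlabeled vertices in good blocks. Its diameter is less than $\ell$. Otherwise it would have $\ell$ vertices within nine blocks, and one of those blocks would be bad.

Call an island *small* if its diameter is less than $L/10$, and *large* otherwise. A small island $K$ can be regarded as a subset of the plane. Let $\bar K$ be $K$ with its holes filled. In each component of the complement of $K$, the vertices adjacent to $K$ form a connected set. Indeed, the edges between that component and $K$ form a cycle of the dual lattice, and consecutive edges of the cycle belong to a common triangle. These vertices lie outside $Z$, so they share one label. This has two consequences.

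(a) If $X(\Gamma)$ is a small island, then $\eta$ is compatible with a contour on $\Gamma$.

(b) Suppose two vertices lie in no $\bar K$ with $K$ small, and are joined by a path avoiding the large islands. Rerouting the path along the outer boundary of each small island it meets gives a path outside $Z$. So the two vertices are labeled, and their labels agree.

A vertex adjacent to a large island lies in no $\bar K$, since a large island does not fit into a hole of a small one. Suppose large islands exist, and let $\Gamma$ consist of the bad blocks of all of them. By (b), $\eta$ is compatible with a contour on $\Gamma$.

If the event $\lambda_x=\lambda_y\neq*$ fails, (b) shows that one of the following occurs.

- *There is a large island.* Each component of the above $\Gamma$ has at least $cL/\ell$ blocks. The number of such sets of size $n$ is at most $C^nL^{C\ell n/L}$, which is at most $C'^n$ because $L\ge\ell^2$.
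- *The point $x$ or $y$ lies in $\bar K$ for a small island $K=X(\Gamma)$.* Then $\Gamma$ is connected and lies within distance $C\ell|\Gamma|$ of that point. There are at most $C^n$ such sets of size $n$, and (a) applies.
- *There is an unlabeled vertex within distance $\ell$ of $x$ or $y$.*

By Lemma 4.2, the first two events have probability at most $\sum_{n\ge1}(C\ell)^ne^{-\ell^{1/4}n}\le1/\ell$. By (4.6), the third has probability at most $C\ell^{-2}$. ∎

### 4.3 Proof of Lemma 4.2

Fix a contour of size $n$. We cut the Hamiltonian around $X$, construct operators that erase the contour, and compare the energy gained with the entropy lost.

**Step 1: the cut.** Call a vertex of $O$ *kept* if it has color $\sigma_O$ and distance greater than $5$ from $X$. Kept vertices of different components are more than $10$ apart. A triangle is *kept* if it contains a kept vertex. An edge is *outer*, *seam* or *inner* according to whether it belongs to two, one or no kept triangles.

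All edges in $X$ are inner. Inner and seam edges lie within distance $8$ of $X$. A seam edge is on the rim of a kept vertex $x$, and also on the rim of a vertex of the same color that is not kept. Thus $\operatorname{dist}(x,X)\le7$, and there are at most $C\ell n$ seam edges.

Moreover, $B_7(x)$ contains a vertex of $O$ adjacent to $X$. In a compatible configuration this vertex has label $\sigma_O$, so $\chi_x=1$. Hence all seam edges are empty in compatible configurations.

Let $\tilde h_T$ be the partial expectation of $h_T^\mu$ in the empty state of the seam edges of $T$. Set

$$
H_{\rm out}=\sum_{T\text{ kept}}\tilde h_T,\qquad H_{\rm in}=\sum_{T\text{ not kept}}\tilde h_T .
$$

These operators act on the outer and the inner edges, respectively.

If $p_T$ projects onto empty seam edges of $T$, then $p_T(\tilde h_T-h_T^\mu)p_T=0$. The Cauchy–Schwarz inequality gives $\tilde h_T-h_T^\mu\le\epsilon+C\epsilon^{-1}(1-p_T)$ for every $\epsilon>0$. Put $g=\kappa\ell/1600$, and take $\epsilon$ to be a small multiple of $\kappa$. With $N_{\rm seam}$ the number of magnons on the seam,

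$$
H_{\rm out}+H_{\rm in}\le H+gn+C\kappa^{-1}N_{\rm seam}.\tag{4.7}
$$

**Step 2: the inner system.** Extend a vector $\phi$ on the inner edges by placing a localized magnon at every kept vertex and leaving all other outer and seam edges empty. By (2.1), the extension has energy $\langle\phi,H_{\rm in}\phi\rangle$. Let $\Lambda=\{x:B_{2r+3}(x)\subset X\}$, which contains the blocks of $\Gamma$. Then (4.1) implies

$$
H_{\rm in}\ge\kappa\sum_{x\in\Lambda}Q_x .\tag{4.8}
$$

Apply Lemma 4.1 with $E$ the set of inner edges, for which $n_\partial\le Cr\ell n$. By (4.2),

$$
\log\operatorname{Tr}e^{-\beta H_{\rm in}/2}\le Cr\ell n.\tag{4.9}
$$

Let $N_*$ be the number of unlabeled vertices in the blocks of $\Gamma$. By (4.4) and (4.8), $\frac12H_{\rm in}\ge\frac\kappa4N_*-gn$. Since $\frac\kappa4\cdot\frac{\ell n}{100}=4gn$, subtracting this from (4.7) gives

$$
H_{\rm out}+\tfrac12H_{\rm in}\le H-2gn+V,\qquad V:=\frac\kappa4\Big(\frac{\ell n}{100}-N_*\Big)_++C\kappa^{-1}N_{\rm seam}.\tag{4.10}
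$$

The function $V\ge0$ vanishes on compatible configurations. Changing $\eta$ on one triangle changes $V$ by at most $C/\kappa$. Only $C\ell^2n$ triangles affect $V$ at all.

**Step 3: erasing the contour.** Translate the outer edges of each component $O$ by the vector in $\{0,\pm(1,0)\}$ that takes color $\sigma_O$ to color $0$. The translates of different components remain disjoint. Extend this map to a permutation of all edges, and let $\mathcal U$ be the corresponding unitary.

The edges not covered by the translates include the star and rim of each color-$0$ vertex that is not a translated kept vertex. Consider the state of the uncovered edges with a localized magnon at each such vertex and no other magnons. Let $\phi_0$ be the vector on the inner and seam edges that $\mathcal U$ carries to this state.

Let $(\xi_i)$ be an orthonormal basis for the inner and seam edges consisting of eigenvectors of $\frac\beta2H_{\rm in}$, with eigenvalues $\theta_i$. Define

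$$
K_i=\mathcal U\,\big(|\phi_0\rangle\langle\xi_i|\otimes1_{\rm outer}\big).
$$

By (2.1) and translation covariance,

$$
\sum_iK_i^*K_i=1,\qquad\sum_iK_i^*HK_i=H_{\rm out},\qquad\sum_i\theta_iK_i^*K_i=\tfrac\beta2H_{\rm in}.
$$

Put $q=\sum_ie^{-\theta_i}$. The bound (4.9) and the count of seam edges give $\log q\le Cr\ell n$. Since $r=O(\sqrt{\log\ell})$, (4.2) implies, for large $\ell$,

$$
\log q\le\tfrac12\beta gn.\tag{4.11}
$$

**Step 4: energy and entropy.** Let $f=e^{-\delta V}$ and $p=\omega(f^2)$, where $\delta=c_1\kappa^{3/2}\ell^{-1/2}$ and $c_1$ is a small constant. The probability we want to bound is at most $p$.

Let $|u\rangle$ run over an eigenbasis of $H$, with energies $E_u$ and Gibbs weights $\omega_u$. The nonnegative numbers $W_{iuv}=\omega_u|\langle v|K_if|u\rangle|^2$ sum to $p$, and

$$
\sum_{i,u,v}W_{iuv}\,e^{-\beta(E_v-E_u)-\theta_i}=\sum_ie^{-\theta_i}\,\omega(K_if^2K_i^*)\le q .
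$$

Jensen's inequality and (4.10) give

$$
\begin{aligned}
p\log\frac pq&\le\beta\Big[\omega\big(f(H_{\rm out}+\tfrac12H_{\rm in})f\big)-\omega(f^2H)\Big]\\
&\le\beta\Big[-2gnp+\omega(f^2V)-\tfrac12\omega\big([f,[f,H]]\big)\Big].
\end{aligned}\tag{4.12}
$$

The matrix elements of $[f,[f,h_T^\mu]]$ are $(f(\eta)-f(\eta'))^2\langle\eta|h^\mu_T|\eta'\rangle$. They vanish unless $\eta$ and $\eta'$ agree outside $T$. In that case, since $\delta\le\kappa$,

$$
(f(\eta)-f(\eta'))^2\le C(\delta/\kappa)^2f(\eta)f(\eta').
$$

By the Schur test, $[f,[f,h_T^\mu]]=fJ_Tf$ with $\|J_T\|\le C(\delta/\kappa)^2$. At most $C\ell^2n$ triangles contribute. For small $c_1$, therefore,

$$
\big|\omega([f,[f,H]])\big|\le C(\delta/\kappa)^2\ell^2np\le gnp .
$$

A second use of Jensen's inequality gives

$$
\exp\big(2\delta\,\omega(f^2V)/p\big)\le\omega(f^2e^{2\delta V})/p=1/p .
$$

Insert these two bounds and (4.11) into (4.12). As $\beta\ge2\delta$, we obtain

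$$
\tfrac12\beta gn\le\Big(1+\frac\beta{2\delta}\Big)\log\frac1p\le\frac\beta\delta\log\frac1p .
$$

Thus $p\le e^{-\delta gn/2}$. Finally, (4.2) gives $\delta g=c\kappa^{5/2}\ell^{1/2}\ge c\,\ell^{3/8}r^{-5}\ge2\ell^{1/4}$ for large $\ell$. ∎

### 4.4 Proof of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* Since $r^2\le C\log\ell$, there is $C_2$ such that $\beta\mu\ge C_2\log^2\ell$ implies the second condition in (4.2). Choose

$$
\ell=\big\lfloor\exp\sqrt{\beta\mu/C_2}\big\rfloor .
$$

If $C_*$ is large enough, then $\ell$ is as large as required and $\ell\ge\mu^{-20}$. So (4.2) holds for all large $L$.

Let $\vartheta(\eta)$ be the fraction of vertices $y$ for which $\lambda_0=\lambda_y\ne*$ fails. Proposition 4.3 gives $\omega(\vartheta)\le C/\ell$. Note also that $m_L=-L^{-2}\sum_e\zeta^{\operatorname{col}(e)}n_e$.

Suppose $\lambda_0=\sigma$. Then all but $\vartheta L^2$ of the $L^2/3$ vertices of color $\sigma$ have $\chi_y=1$. The magnon on the star of each such vertex contributes exactly $\frac12L^{-2}$ to $\operatorname{Re}(\zeta^{-\sigma}m_L)$. All other magnons lie on stars or rims of the exceptional vertices. Hence

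$$
|m_L|\ge\tfrac16-C\vartheta .
$$

If $\lambda_0=*$, then $\vartheta=1$ and this bound is trivial. Therefore $\omega(|m_L|)\ge\frac16-C/\ell$. The theorem follows with $c_*=1/(2\sqrt{C_2})$, after enlarging $C_*$. ∎

*Proof of Corollary 1.2.* A weak-$*$ limit point of the torus Gibbs states is a translation-invariant KMS state [12]. Proposition 4.3 concerns local observables, so it holds in this state too.

Put $u_x=\zeta^{\lambda_x}$, with $u_x=0$ if $x$ is unlabeled. Up to a cube root of unity, $u_x$ is a translate of $u_0$, and this root is a character of $\mathbb Z^2$. By the mean ergodic theorem, the averages of $u_x$ over growing squares converge on the cyclic vector of the GNS representation. These averages are bounded and commute asymptotically with all local observables. They therefore converge strongly to a central element $m$.

Proposition 4.3 gives $m\ne0$. Translation by $(1,0)$ multiplies $m$ by a primitive cube root of unity. Divide $\mathbb C\setminus\{0\}$ into three half-open sectors of angle $2\pi/3$. The corresponding spectral projections of $m$ are central, mutually orthogonal and permuted cyclically by this translation. In particular, they are all nonzero. Conditioning the state on them gives the three disjoint KMS states. ∎
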